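\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{asmptn}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Maximal BRW Local Time]{A Limit Law for the Maximal Local Time of
Critical Branching Random Walk in Dimension 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The largest number $M$ of visits paid to a single site by a critical
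branching random walk on $\Z^4$ is studied, for offspring laws with
variance $\sigma^2$ and a finite exponential moment. It is shown that,
conditionally on survival to generation $t$, the variable
$\frac{\pi}{2\sigma}\sqrt M-\log t-\frac12\log\log t$ converges in law
to a randomly shifted Gumbel variable. Without conditioning,
$\PP(M\ge m)$ is asymptotic to a constant multiple of
$m^{1/4}\exp(-\pi\sqrt m/(2\sigma))$. The argument combines the
recursion for the cumulants of local time with a change of measure. The
third cumulant is responsible for the positive sign of the second-order
term.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Local times of critical branching random walks}
A critical branching random walk on $\Z^d$ that lives for $t$
generations places about $t^2$ particles in a region of about $t^{d/2}$
sites. In low dimensions the sites are crowded, and the visit counts,
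after scaling, approach a continuous random function; for $d=2,3$ see
\citet{LZ}. In dimension four the two orders of magnitude agree, and
large counts occur only at exceptional sites. The aim of this article is
to find the limit law of the largest count in that dimension.

The process starts with one particle at the origin of $\Z^4$. Each
particle independently has a random number of children, and each child
is placed independently at a uniformly chosen neighbor of its parent's
site.

\begin{asmptn}
The offspring law has mean $1$, variance $\sigma^2>0$, and a finite
exponential moment.
\end{asmptn}

The \emph{local time} $L(x)$ is the number of particles, of all
generations, located at $x$. We write $M=\max_xL(x)$.

\subsection{Thick points in the critical dimension}
Dimension four is to branching random walk what dimension two is to
ordinary random walk. For the planar walk, the leading order of the
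maximal local time was conjectured by \citet{ET} and established by
\citet{DPRZ}. \citet{Rosen} proved tightness of the centered maximum in
the two-dimensional Brownian problem, and \citet{BL} obtained a limit law
for random walk on a regular tree. For limit laws in the related problem
of two-dimensional cover times, see \citet{DRZ} and \citet{Zhou}.

Less is known for branching systems in dimension four. The local time at
a distant site, given that it is positive, is of logarithmic size and
asymptotically exponential; see \citet{LGM} for super-Brownian motion and
\citet{CL} for the lattice. The tail of $L(0)$ is stretched exponential
\citep{AHJ}, and \citet{AS} treat the time spent in a ball.

The closest earlier work is that of \citet{BHJ}. For critical branching
Brownian motion they found the dimension of the set of thick points and
the leading order of the maximal thickness. There, thickness is measured
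by the number of \emph{pioneers} of a unit ball, that is, of particles
that are the first in their line of descent to enter it. For local times
on $\Z^4$ their lower bound covers all thicknesses, but their upper bound
covers only a restricted range. They also ask whether the finer
two-dimensional theory has a counterpart in dimension four.

\subsection{Limit law for the maximum}
Our main result gives the first two terms of $\sqrt M$ and the limiting
distribution of the remainder.

\begin{thm}\label{thm:law}
There is a random variable $\mathcal Z$ with values in $(0,\infty)$ such
that, for every real $z$,
\[
\lim_{t\to\infty}\PP\Big(\frac{\pi}{2\sigma}\sqrt M\le\log t+\frac12\log\log t+z
\ \Big|\ \text{generation $t$ is not empty}\Big)
=\EE\exp(-\mathcal Ze^{-4z}).
\]
\end{thm}

\begin{thm}\label{thm:tail}
There is a constant $C_*\in(0,\infty)$ such that, as $m\to\infty$,
\[
\PP(M\ge m)\sim C_*\,m^{1/4}\exp\Big(-\frac{\pi\sqrt m}{2\sigma}\Big).
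\]
\end{thm}

Both theorems are proved in \S\ref{sec:proof}.

\begin{remark}
For branching Brownian motion and the planar Gaussian free field, the
second-order term of the maximum is negative \citep{Bramson,BDZ}. Here it
is positive, for the following heuristic reason. Put
$\beta=4\sigma^2/\pi^2$. In a region of radius $e^T$, the tail of
$L(x)/\beta$ decays at exponential rate $1/(T+\log T+O(1))$, where the
term $\log T$ comes from the third cumulant. A barrier argument then
locates the maximum $m$ by
$e^{4T}T^{-2}\exp(-m/(\beta(T+\log T)))\asymp1$. This gives
$\sqrt{m/\beta}=2T+\frac12\log T+O(1)$. Without the third cumulant the
coefficient would be $-\frac12$.
\end{remark}

\begin{remark}
The shift $\mathcal Z$ arises as a limit in law of multiples of the sums
\eqref{eq:D}, which resemble a derivative martingale. We do not identify
it as a functional of super-Brownian motion, and we do not compute $C_*$.
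\end{remark}

\subsection{Cumulants and likelihood ratios}
Our starting point is the method of \citet{LZ}, which builds on
\citet{Sugitani}. Conditioning on the first generation gives a closed
recursion for the cumulants of an occupation statistic, and this
recursion can be estimated by induction with Green function weights. The
estimates then control a likelihood ratio that is built from the
occupation statistics. In \citet{LZ} that ratio leads to an epidemic
model. Here it leads to a process that is pushed to visit one site very
often, and we run the cumulant recursion under the new law as well as the
old.

Several other ideas are borrowed. Time-dependent exponential tilting of a
critical Galton--Watson process is due to \citet{NV}. The use of pioneers
on a sequence of spheres follows \citet{AS} and \citet{BHJ}; the latter
also found a double-logarithmic shift in the one-point Laplace transform.
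Barriers and modified second moments come from \citet{Bramson},
\citet{Aidekon} and \citet{BDZ}, and barrier estimates for a critical
Galton--Watson process were proved by \citet{BRZ}. The Poisson
approximation in \S\ref{ssec:conv} is a version, with random intensity,
of the local dependence argument of \citet{AGG}.

\subsection{Notational conventions}
We write $B(x,r)$ for the closed Euclidean ball in $\Z^4$, and
$\ip z=|z|\vee1$. The set $\partial D$ consists of the points of $D$ with
a neighbor outside $D$, and $\bar U$ is $U$ together with its neighbors.
Let $P$ and $G$ be the transition operator and the Green function of
simple random walk. Put
\[
\beta=4\sigma^2/\pi^2,\qquad g=G/\beta,\qquad g_y=g(\cdot-y).
\]
Constants $c,C$ may depend on the offspring law and on the quantities
$j_0,\theta,\xi,f_0$ introduced below. Other dependence is indicated.

We use four known facts. The first two are in \citet{LL}: see Theorem
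4.3.1 for (F1), and for (F2) average the harmonic measure bounds of \S6.3
over radii. Fact (F3) follows from \citet{LS}, applied to each
coordinate. Fact (F4) consists of the theorems of Kolmogorov and Yaglom
\citep{AN}.
\begin{itemize}
\item[(F1)] $g(z)=(2\sigma^2|z|^2)^{-1}+O(|z|^{-4})$.
\item[(F2)] If $f\ge0$ is subharmonic on $B(y,r)$, $r\ge1$, then
$f(y)\le Cr^{-4}\sum_{z\in B(y,r)}f(z)$.
\item[(F3)] The branching random walk leaves $B(0,r)$ with probability at
most $Cr^{-2}$.
\item[(F4)] Generation $t$ is nonempty with probability
$\sim2/(\sigma^2t)$. Given this event, its size divided by $t$ converges
in law to an exponential variable.
\end{itemize}

\section{Local time near a point in $d=4$}\label{sec:point}

Let $T$ be a large real number, and put
\[
R=e^{T-j_0},\qquad\Lambda=B(0,R),\qquad\lambda(s)=\frac1{s+\log s}.
\]
The constant $j_0$ is fixed after Lemma \ref{lem:cum}. Until
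\S\ref{ssec:end}, \emph{particles outside $\Lambda$ have no children}.

\subsection{Estimates on cumulants}
Let $U\subset\Lambda$ and let $h$ be a function on $\Z^4$. Define
$\Sigma_h$ to be the sum of $h$ over the positions of those particles
whose strict ancestors all lie in $U$. Put
$K_h(z)=\log\EE_ze^{\Sigma_h}$, where $\EE_z$ refers to one initial
particle at $z$. If $q$ is the offspring generating function, then
conditioning on the first generation gives
\begin{equation}\label{eq:rec}
K_h=h+\one_U\,\A K_h,\qquad\text{where}\quad\A v=\log q(Pe^v).
\end{equation}
The operator $\A$ is monotone. Induction on the number of generations
therefore gives a comparison principle:
\begin{equation}\label{eq:comp}
\text{if $h,v\ge0$ and $v\ge h+\one_U\A v$ on $\bar U$, then $K_h\le v$ on $\bar U$.}
\end{equation}
The four lemmas of this subsection are proved in the Appendix.

\begin{lemma}\label{lem:tilt}
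Given $\varepsilon>0$, the following holds if $j_0$, and then $T$, are
large enough. For each $y\in\Lambda$ there is a function $v$ with
$0\le v\le\varepsilon g_y$ on $\bar\Lambda$ such that
$v\ge\lambda(T)\one_y/\beta+\A v$ on $\Lambda$, and
$v(z)\ge\lambda(s)g_y(z)$ whenever $z\in\Lambda$ and
$|T-\log\ip{z-y}-s|\le1$.
\end{lemma}

\begin{lemma}\label{lem:cum}
There is $\varepsilon>0$ with the following property. Suppose that
$h_0\ge0$ and $K_{h_0}\le\varepsilon g_y$ on $\bar U$. Let $\kappa_m(z)$
be the $m$th cumulant of $\Sigma_h$ under the law
$\exp(\Sigma_{h_0}-K_{h_0}(z))\,\PP_z$. Assume that either
\begin{itemize}
\item[(i)] $U=\Lambda\setminus D$ with
$B(y,r/2)\subset D\subset B(y,2r)$ and $r\ge4$, the function $h$ vanishes
off $D$, and $|h|\le\delta g_y$ on $\partial D$; or
\item[(ii)] $U=\Lambda$, $h=\one_y$ and $r=\delta=1$.
\end{itemize}
Then $|\kappa_m(z)|\le C\delta^mg_y(z)(\ip{z-y}/r)^{m/20}$ for $z\in U$
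and $m\le20$.
\end{lemma}

In case (i), polarization gives the corresponding bound for joint
cumulants. We fix $j_0$ so that Lemma \ref{lem:tilt} holds with the
$\varepsilon$ of Lemma \ref{lem:cum}.

Let $\bar T=\lfloor T\rfloor$. A \emph{level} is an integer
$i\in[j_*,\bar T-j_*]$, where $j_*$ is a sufficiently large constant. Put
\begin{gather*}
s_i=iT/\bar T,\qquad r_i=e^{T-s_i},\qquad\lambda_i=\lambda(s_i),\\
\tau_i=\bar T-i,\qquad\rho_i=i\tau_i/\bar T,\qquad d_i=\lceil r_i/\rho_i^2\rceil .
\end{gather*}
Then $1/\rho_i=1/i+1/\tau_i$ and $1/3\le d_{i+1}/d_i\le2/5$. A
\emph{chain for} a point $y\in B(0,3R/4)$ is a sequence of balls
$D_i=B(a_i,r_i)$, indexed by an interval of levels, with
$|a_i-y|\le10d_i$. The balls of a chain are nested.

\begin{lemma}\label{lem:three}
Let $D_i,D_{i+1}$ be a chain for $y$. Take $U=\Lambda\setminus D_{i+1}$,
$h=g_y\one_{D_{i+1}}$ and $h_0=0$. Then on $\partial D_i$,
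\[
\frac{\kappa_1}{g_y}=1+O(e^{-2i}),\qquad
\frac{\kappa_2}{g_y}=\frac{2T}{\bar T}+O(\rho_i^{-2}),\qquad
\frac{\kappa_3}{g_y}=12+O(\rho_i^{-1}).
\]
\end{lemma}

\begin{lemma}\label{lem:two}
Let $0<4|y-y'|\le r$, $U\subset B(y,\exp(4T^{1/3}))$ and
$h=\lambda(T)(\one_y+\one_{y'})/\beta$. If $z\in U$ and
$r/2\le|z-y|\le2r$, then
\[
K_h(z)\le\Big[\lambda(T)+\lambda(T)^2\Big(\log r+C\log\frac r{|y-y'|}\Big)\Big](g_y+g_{y'})(z).
\]
\end{lemma}

\subsection{Likelihood ratios}
Fix a chain with first level $i_0$. We allow any finite initial
configuration that has no particle in
$D_{i_0}\setminus\partial D_{i_0}$. The pioneers of $D_i$ lie on
$\partial D_i$; let $\Pi_i$ be their counting measure. Let $\F_i$ be
generated by the particles with no strict ancestor in $D_i$. Given
$\F_i$, the pioneers start independent branching random walks. Define
\begin{gather*}
Y_i(y)=\sum_z\Pi_i(z)g_y(z),\qquad Z_i(y)=\lambda_iY_i(y),\\
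b_i=4s_i-2\log s_i+14\log\rho_i,\qquad W_i(y)=b_i-Z_i(y).
\end{gather*}
We call $(b_i)$ the \emph{barrier}. For a chain for $y$, let $Q_y$ be the
law whose density on $\F_k$ is
\[
\frac{dQ_y}{d\PP}=\prod_{i_0\le i<k}\frac{e^{Z_{i+1}(y)}}{\EE[e^{Z_{i+1}(y)}\mid\F_i]} .
\]
The denominators are finite, by Lemma \ref{lem:tilt} and \eqref{eq:comp}.

\begin{prop}\label{prop:step}
Let $(D_i)$ be a chain for both $x$ and $y$. On the event
$\{W_i(x)\ge0\}$,
\begin{equation}\label{eq:norm}
\log\EE[e^{Z_{i+1}(y)}\mid\F_i]=Z_i(y)+O(\rho_i^{-3/2}).
\end{equation}
On the same event, under $Q_y$ and given $\F_i$, the increment
$W_{i+1}(x)-W_i(x)$ has mean $W_i(x)/i+O(\rho_i^{-3/4})$, variance
$8-2W_i(x)/i+O(\rho_i^{-3/4})$, and twentieth moment at most $C$.
\end{prop}

\begin{proof}
On $\partial D_i$ and $\partial D_{i+1}$ we have
$g_y=(1+O(\rho_i^{-2}))g_x$. Hence $Y_i(x)$ and $Y_i(y)$ are $O(i^2)$.
Write $\lambda=\lambda_{i+1}=1/i+O(i^{-2}\log i)$. By Lemma
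\ref{lem:tilt}, Lemma \ref{lem:cum} applies to
$h_0=\lambda'g_y\one_{D_{i+1}}$ for all $\lambda'\in[0,\lambda]$.
Taylor's formula and Lemma \ref{lem:three} show that the left side of
\eqref{eq:norm} equals
\[
Y_i(y)\big[\lambda+(T/\bar T)\lambda^2+2\lambda^3+O(\lambda^2\rho_i^{-2})\big].
\]
On the other hand,
$1/\lambda_i=1/\lambda-T/\bar T-\lambda+O(i^{-2}\log i)$, so that
\[
\lambda_i=\lambda+(T/\bar T)\lambda^2+2\lambda^3+O(i^{-4}\log i).
\]
This proves \eqref{eq:norm}.

Under $Q_y$, the contributions of the pioneers of $D_i$ to $Y_{i+1}(x)$
are still independent. Expand their cumulants in $\lambda'$ in the same
way. The mean of $Y_{i+1}(x)$ is
$Y_i(x)(1+2\lambda+O(\lambda^2+\lambda\rho_i^{-2}))$, its variance is
$Y_i(x)(2+O(\lambda+\rho_i^{-2}))$, and its cumulants of orders up to
$20$ are $O(Y_i(x))$. So the increment of $Z(x)$ has mean $Z_i(x)/i$ and
variance $2Z_i(x)/i$, up to errors $O(\rho_i^{-3/4})$, and has bounded
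cumulants. Finally, $b_i/i$ and $b_{i+1}-b_i$ are both
$4+O(\rho_i^{-3/4})$.
\end{proof}

Summing \eqref{eq:norm} gives the form of the likelihood ratio. On the
event that $W_i(x)\ge0$ for $i_0\le i<k$,
\begin{equation}\label{eq:LR}
\frac{dQ_y}{d\PP}\Big|_{\F_k}
=\exp\big\{Z_k(y)-Z_{i_0}(y)+O\big((i_0\wedge\tau_k)^{-1/2}\big)\big\}.
\end{equation}

\subsection{Barrier estimates}
Keep a chain for both $x$ and $y$. Define
\begin{gather*}
u_i=u_i(x)=\frac{W_i(x)}{\sqrt{8\rho_i}},\qquad\mu_i=\frac i{\tau_i},\qquad
H(u)=ue^{-u^2/2},\qquad\Phi(u)=(1+u^2)^{-2},\\
V_i^\gamma=V_i^\gamma(x)=\mu_i\big(|H(u_i)|+\rho_i^{-\gamma}\Phi(u_i)\big),\qquad
J_i^\gamma=\{u:H(u)\ge\rho_i^{-\gamma}\Phi(u)\}.
\end{gather*}
The set $J_i^\gamma$ is an interval contained in
$[c\rho_i^{-\gamma},C\sqrt{\log\rho_i}]$. A stopping time $S$, with values
among the levels of the chain, is \emph{admissible} if $u_i\ge0$ for all
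$i<S$. We write $E^y$ for expectation under $Q_y$ given $\F_{i_0}$.

\begin{lemma}\label{lem:ballot}
{\rm(a)} If $S$ is admissible and
$\gamma\in\{\frac18,\frac1{16},\frac1{32}\}$, then
\[
E^y\Big[V_S^\gamma+\sum_{i<S}\mu_i\rho_i^{-1-\gamma}\Phi(u_i)\Big]\le CV_{i_0}^\gamma .
\]
{\rm(b)} Let $u_{i_0}\ge0$, $i_0\le j\le n$ and
$\gamma\in\{\frac18,\frac1{16}\}$. For $j\le i<n$, let $B_i\in\F_{i+1}$
satisfy $Q_y(B_i\mid\F_i)\le C\rho_i^{-2}$ on $\{u_i\ge0\}$. Let $S$ be
the first $i\in[j,n]$ such that $u_i\notin J_i^\gamma$, or such that
$i>j$ and $B_{i-1}$ occurs; put $S=\infty$ if there is none. Then
\[
E^y\big[V_S^{1/8};\ S\le n,\ u_i\ge0\text{ for all }i<S\big]
\le C(j\wedge\tau_n)^{-\gamma/2}V_{i_0}^{\gamma/2}.
\]
\end{lemma}

\begin{proof}
Condition on $\F_i$, suppose that $u=u_i\ge0$, and write $\rho=\rho_i$.
We have $\rho_{i+1}/\rho=(1+1/i)(1-1/\tau_i)$. By Proposition
\ref{prop:step}, the increment $u_{i+1}-u$ has mean $u/(2\rho)$ and
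variance $1/\rho$, up to errors $O(\rho^{-5/4}(1+u))$. Its fourth central
moment is $O(\rho^{-2})$. Let $O_i=\{u_{i+1}<-\rho^{-1/8}/10\}$. Markov's
inequality gives
\begin{equation}\label{eq:jump}
Q_y\big(|u_{i+1}-u|>\tfrac{1+u}2\mid\F_i\big)\le C\rho^{-2}\Phi(u),\qquad
Q_y(O_i\mid\F_i)\le C\rho^{-3/2}\Phi(u).
\end{equation}

Let $f$ be $H$ or $\Phi$, so that $|f^{(m)}(u)|\le C(1+|u|)^{-4-m}$ for
$m\le3$. Expand $f(u_{i+1})$ to second order about $u$. If
$|u_{i+1}-u|\le(1+u)/2$, the remainder is at most
$C(1+u)^{-7}|u_{i+1}-u|^3$. Otherwise it is at most $C(1+u)^{-4}$ times
the fourth power of the centered increment. Since
$\mu_{i+1}/\mu_i=1+1/\rho+O(\rho^{-2})$, we obtain
\begin{equation}\label{eq:gen}
E^y[\mu_{i+1}f(u_{i+1})\mid\F_i]
=\mu_i\big[f(u)+\rho^{-1}\mathcal Lf(u)+O(\rho^{-5/4}\Phi(u))\big],
\end{equation}
where $\mathcal Lf=\frac12f''+\frac12uf'+f$. Direct calculation gives
\[
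\mathcal LH=0,\qquad\mathcal L\Phi=\Big(-1+\frac{12u^2}{(1+u^2)^2}\Big)\Phi .
\]
So there is $C_1$ with $\mathcal L\Phi\le C_1H-\frac34\Phi$ on
$[0,\infty)$.

Put $c_i=1+C_1\sum_{l\ge i}\rho_l^{-1-\gamma}$, the sum being over
levels. Then $1\le c_i\le2$, because $j_*$ is large. Let
$\widetilde V_i=\mu_i(c_iH(u_i)+\rho_i^{-\gamma}\Phi(u_i))$. By
\eqref{eq:gen} and the bound
$\rho_{i+1}^{-\gamma}\le\rho^{-\gamma}(1+1/(4\rho))$,
\[
E^y[\widetilde V_{i+1}\mid\F_i]\le\widetilde V_i-\tfrac14\mu_i\rho^{-1-\gamma}\Phi(u).
\]
Moreover
$\widetilde V_{i+1}\ge\frac12V_{i+1}^\gamma-C\mu_i\one_{O_i}$. Optional
stopping now gives (a), since by \eqref{eq:jump} the terms
$\mu_i\one_{O_i}$ are absorbed by the negative drift.

For (b), suppose first that $u_S\notin J_S^\gamma$ and $O_{S-1}$ fails.
Then
\[
V_S^{1/8}\le C\mu_S\rho_S^{-\gamma}\Phi(u_S)\le C\rho_S^{-\gamma/2}V_S^{\gamma/2}.
\]
In the remaining cases, \eqref{eq:jump} bounds the conditional expectation
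of $V_{i+1}^{1/8}$ on $B_i$ or on $O_i$ by
$C\mu_i\rho^{-3/2}\Phi(u)$. Apply (a) with $\gamma/2$ to both
contributions.
\end{proof}

The next lemma is a local limit theorem. In it, and throughout
\S\ref{sec:proof}, we fix large integers $j$ and $\tau$ and put
$n=\bar T-\tau$. The symbol $o(1)$ denotes a quantity that vanishes,
uniformly in the remaining data, when we let \emph{$T\to\infty$, then
$\tau\to\infty$, then $j\to\infty$}. We write $o_T(1)$ when the first
limit suffices.

\begin{lemma}\label{lem:llt}
In Lemma \ref{lem:ballot}(b) take $x=y$, $i_0=j$ and $\gamma=\frac18$,
and suppose that $H(u_j)\ge\frac12\rho_j^{-1/16}\Phi(u_j)$. Put
\[
\G_k=\{S>k\},\qquad
\nu_k(du)=\frac{\mu_k}{\mu_jH(u_j)}\,Q_x(u_k\in du,\ \G_k\mid\F_j).
\]
Then $\int\Phi\,d\nu_k\le C\rho_k^{1/16}$. If $f$ is continuous,
$0\le f\le H^+$, and $f$ does not depend on $T$ (it may depend on $j$ and
$\tau$), then
\begin{equation}\label{eq:llt}
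\int f\,d\nu_n=\sqrt{2/\pi}\int_0^\infty uf(u)\,du+o(1).
\end{equation}
\end{lemma}

\begin{proof}
The hypothesis gives $V_j^{1/16}\le3\mu_jH(u_j)$. So the first claim
follows from Lemma \ref{lem:ballot}(a).

\medskip\noindent\textbf{A. Weak convergence.}
For $\chi\in[\frac12,1]$, replace $\bar T$ in the definitions of
$\tau_i,\rho_i,\mu_i,u_i$ by the real number $\bar T'$ for which
$\rho_n'=\chi\rho_n$. Leave $W_i$ unchanged. For $i\le n$ we have
$\rho_i/3\le\rho_i'\le\rho_i$, so \eqref{eq:gen} also holds for the
primed quantities. In addition,
$\mu_i'|f(u_i')|\le C\mu_i|f(u_i)|$ for $f=H$ and $f=\Phi$.

Sum the primed form of \eqref{eq:gen}, with $f=H$, up to $S\wedge n$.
Lemma \ref{lem:ballot}(a) controls the error terms, and Lemma
\ref{lem:ballot}(b) controls the event $\{S\le n\}$. Therefore
\[
E^x[\mu_n'H(u_n');\G_n]=\mu_j'H(u_j')+O\big((j\wedge\tau)^{-1/16}\big)\mu_jH(u_j).
\]
As $T\to\infty$, we have $\mu_n'/\mu_n\to1/\chi$, $\mu_j'/\mu_j\to1$ and
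$u_j'/u_j\to1$. Hence
\[
\int e^{-(1/\chi-1)u^2/2}H(u)\,\nu_n(du)=\chi^{3/2}+o(1),\qquad\tfrac12\le\chi\le1.
\]
These are Laplace transforms in the variable $u^2$, on an interval that
includes $0$. So $H\,d\nu_n$ converges weakly to the probability measure
$\sqrt{2/\pi}\,u^2e^{-u^2/2}du$ on $(0,\infty)$.

\medskip\noindent\textbf{B. Smoothing.}
It suffices to prove the inequality $\le$ in \eqref{eq:llt}, because it
can then be applied to $H^+-f$. Fix a small $\eta>0$, and put
$k=\lfloor\eta\tau\rfloor$ and $n'=n-k$. Part A also applies at level
$n'$. By this and Lemma \ref{lem:ballot}(a), paths with
$u_{n'}\notin[\eta,1/\eta]$ contribute at most $C\eta+o(1)$ to
$\int f\,d\nu_n$. For the other paths, \eqref{eq:LR} gives
\begin{equation}\label{eq:smooth}
E^x[f(u_n);\G_n\mid\F_{n'}]\le(1+o(1))\,\EE[e^{Z_n-Z_{n'}}f(u_n)\mid\F_{n'}].
\end{equation}

Here $Y_{n'}\sim4T^2$. Given $\F_{n'}$, the variable $Y_n$ is a sum of
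$O(T^2)$ independent terms with bounded fourth moments, by Lemma
\ref{lem:cum}; these two bounds may depend on $\tau$. Thus $Z_n-Z_{n'}$
is asymptotically normal under $\PP$ as $T\to\infty$. Apply Lemma
\ref{lem:three} at each of the $k$ steps. It shows that the mean is
$-4k+o_T(1)$ and the variance is $8k+O(1/\tau)+o_T(1)$.

The integrand on the right of \eqref{eq:smooth} is a bounded continuous
function of $Z_n-Z_{n'}$. The factor $e^{Z_n-Z_{n'}}$ moves the Gaussian
mean to $4k+O(1/\tau)$, while $b_n-b_{n'}=4k+O(1)$. So the right side of
\eqref{eq:smooth} is $\bar f(u_{n'})+o(1)$, where
\[
\bar f(u)=\EE f(\sqrt{1+\eta}\,u+\sqrt\eta\,\mathcal N)
\]
and $\mathcal N$ is standard normal. The Lipschitz constant of $\bar f$
is bounded in terms of $\eta$ alone. Since
$\mu_n/\mu_{n'}=1+\eta+o(1)$, Part A gives
\begin{align*}
\int f\,d\nu_n&\le(1+\eta)\sqrt{2/\pi}\int_0^\infty u\bar f(u)\,du+C\eta+o(1)\\
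&\le\sqrt{2/\pi}\int_0^\infty uf(u)\,du+C\sqrt\eta+o(1).
\end{align*}
Let $\eta\to0$.
\end{proof}

\subsection{Upper bounds for high points}
Fix a real number $\theta$. A site $y$ is \emph{high} if
\begin{equation}\label{eq:high}
\lambda(T)L(y)/\beta\ge4T-2\log T+\theta .
\end{equation}
For a chain for $y$, define the weight
\[
\omega_i(y)=Te^{Z_i(y)-4T}\,V_i^{1/8}(y)\,\one\{\Pi_i\ne0\}.
\]
Note that $TV_i^\gamma\le Ci^2$. By \eqref{eq:LR} and Lemma
\ref{lem:ballot}(a), applied from level $i$,
\begin{equation}\label{eq:super}
\EE[\omega_S(y)\mid\F_i]\le C\omega_i(y)\quad\text{for admissible }S\ge i.
\end{equation}
For one initial particle at the origin and $|y|\ge2r_i$, Lemma
\ref{lem:tilt} and (F3) give
\begin{equation}\label{eq:start}
\EE[e^{Z_i(y)};\Pi_i\ne0]=\EE[e^{Z_i(y)}-1]+\PP(\Pi_i\ne0)\le C|y|^{-2}.
\end{equation}

Let $j_1\ge j_*$. For $\mathcal S\subset B(0,R/2)$ and a level $i\ge j_1$,
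let $\Omega(\mathcal S,i)$ be the following event: whenever
$i\le k\le\bar T-j_1$, $a\in d_k\Z^4$ and
$\dist(a,\mathcal S)\le8d_k$, the pioneers of $B(a,r_k)$ satisfy
$W_k(y)\ge0$ for all $y\in B(a,4d_k)$.

\begin{prop}\label{prop:upper}
{\rm(a)} For any chain for $y$ on the levels $i,\dots,\bar T-j_1$,
\[
\PP\big(y\text{ is high, and }W_l(y)\ge0\text{ at all these levels}\mid\F_i\big)
\le C(j_1)\,\omega_i(y).
\]
{\rm(b)} If no initial particle lies in the balls that define
$\Omega(\mathcal S,i)$, then
\[
\PP(\Omega(\mathcal S,i)^c)\le Cj_1^{-3}\sum_{y:\ \dist(y,\mathcal S)\le13d_i}\sup\EE\,\omega_i(y),
\]
where the supremum is over the possible level-$i$ balls of a chain for
$y$.
\end{prop}

\begin{proof}
(a) Let $k=\bar T-j_1$. Condition on $\F_k$, suppose that $W_k(y)\ge0$,
and put $X=\lambda(T)L(y)/\beta$. Constants in this paragraph may depend
on $j_1$. Since $Y_k(y)=O(T^2)$, Lemmas \ref{lem:tilt} and
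\ref{lem:cum}(ii) give $\EE e^X\le Ce^{Z_k(y)}$. They also show that,
under the law tilted by $e^X$, the variable $X$ has mean at most
$Z_k(y)+C$ and fourth central moment at most $C$. The threshold in
\eqref{eq:high} is at least $b_k-C$. So $y$ is high with conditional
probability at most
\[
CT^2e^{Z_k(y)-4T}(1+W_k(y))^{-4}\,\one\{\Pi_k\ne0\}\le C\omega_k(y).
\]
Now use \eqref{eq:super}.

(b) Suppose that the first violation occurs at level $k$, in the ball
$B(a,r_k)$. For the pioneers of this ball, the function $y\mapsto W_k(y)$
is harmonic on $B(a,r_k/2)$. So $(1-W_k)^+$ is subharmonic there, and
(F2) gives
\[
1\le Cd_k^{-4}\sum_{y\in B(a,5d_k)}(1-W_k(y))^+ .
\]
For each such $y$, extend $B(a,r_k)$ to a chain by choosing centers
$a_l\in d_l\Z^4$ with $|a_l-y|\le2d_l$, for $i\le l<k$. Then
$\dist(a_l,\mathcal S)\le13d_k+2d_l\le8d_l$, so $W_l(y)\ge0$ for $l<k$.
Also
\[
(1-W_k(y))^+\le Ce^{-W_k(y)}\Phi(u_k(y))\one\{\Pi_k\ne0\}
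\le Cr_k^4\rho_k^{-12}\omega_k(y),
\]
because $s_k^2/\mu_k\le CT\rho_k$. By \eqref{eq:super}, the probability of
this first violation is at most
$C\rho_k^{-4}\sum_{y\in B(a,5d_k)}\sup\EE\,\omega_i(y)$. Sum over $a$ and
$k$.
\end{proof}

\begin{cor}\label{cor:box}
Let $D_n=B(x,r_n)\subset B(0,R/2)$. Suppose that $W_n(y)\ge0$ and
$|Z_n(y)-Z_n(x)|\le1$ for all $y\in B(x,8d_n)$. Then, given $\F_n$, the
cube $x+[0,d_n)^4$ contains a high point with probability at most
$Cd_n^4\omega_n(x)$.
\end{cor}

\begin{proof}
Apply both parts of Proposition \ref{prop:upper} to the process started
from $\Pi_n$, taking $\mathcal S$ to be the cube, $i=n+1$ and $j_1=j_*$.
All the points $y$ involved lie in $B(x,8d_n)$. For them,
$\EE[\omega_{n+1}(y)\mid\F_n]\le C\omega_n(y)\le C\omega_n(x)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:law} and \ref{thm:tail}: the maximum}
\label{sec:proof}

\subsection{Strategy}
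Let $\HH_\theta$ be the event that $B(0,R/2)$ contains a high point. Fix
$\xi>0$ and a Lipschitz function $f_0:[0,\infty)\to[0,1]$. Let $X$ be
$R^{-2}$ times the number of particles of generation
$\lfloor\xi R^2\rfloor$ in $\Lambda$, and put $F=f_0(X)$. Both theorems
will follow from the next statement.

\begin{prop}\label{prop:main}
As $T\to\infty$, the quantity $R^2\EE[F;\HH_\theta]$ has a finite limit.
If $f_0\equiv1$ and $\theta=0$, the limit is positive. If $f_0$ vanishes
near $0$, there is a finite measure $\nu$ on $[0,\infty)$ such that, for
every $\theta$,
\[
R^2\EE[F;\HH_\theta^c]\longrightarrow\int\exp(-se^{-\theta})\,\nu(ds).
\]
\end{prop}

High points come in clusters. We therefore count small boxes that contain
a high point and whose pioneers behave regularly at all levels from $j$
to $n$. We show that this modified count detects $\HH_\theta$, compute
its conditional mean at level $j$, and prove that it is nearly Poisson.

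\subsection{A modified count}
The level-$i$ \emph{cells} are the cubes $a+[0,d_i)^4$, $a\in d_i\Z^4$.
Let $a_i(y)$ be the corner $a$ of the level-$i$ cell that contains $y$,
and put $D_i(y)=B(a_i(y),r_i)$. Level-$n$ cells are called \emph{boxes}.
The \emph{core} of a box consists of its points at distance at least
$d_n/\tau$ from its complement. At level $j$ we use the corners in
\[
\mathcal C=\big\{d_jw:\ w\in\Z^4,\ e^{-j/2}\le e^{-j}j^{-2}|w|\le\tfrac12e^{-j_0}-e^{-j}\big\}.
\]
The index set here does not depend on $T$.

For $a\in\mathcal C$, let $\zeta_a$ be the value of $Z_j(a)$ for the ball
$B(a,r_j)$, and let $\F^a$ be the corresponding $\sigma$-field $\F_j$. Put
$\hat u(\zeta)=(4j+12\log j-\zeta)/\sqrt{8j}$. Let $I$ be a compact
interval obtained by moving each endpoint of
$\{\zeta:H(\hat u(\zeta))\ge j^{-1/16}\Phi(\hat u(\zeta))\}$ outward by an
amount between $1$ and $2$. The amounts are chosen in \S\ref{ssec:conv}.
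Define
\begin{equation}\label{eq:D}
\mathcal D_a=j^{-7}e^{\zeta_a-4j}H(\hat u(\zeta_a))\one\{\zeta_a\in I\},
\qquad\mathcal D=\sum_{a\in\mathcal C}\mathcal D_a .
\end{equation}
If $|y-a|\le4d_j$, then $Z_j(y)=\zeta_a(1+O(j^{-2}))$. Hence
$u_j(y)\in J_j^{1/16}$ implies $\zeta_a\in I$. Conversely, if
$\zeta_a\in I$, then $Z_j(y)=\zeta_a+o(1)$,
$H(u_j(y))=(1+o(1))H(\hat u(\zeta_a))$, and $u_j(y)$ satisfies the
hypothesis of Lemma \ref{lem:llt}.

Now let $x\in d_n\Z^4$ have $a=a_j(x)\in\mathcal C$, and use the chain
$D_i=D_i(x)$, $i\le n$. Put
\[
r_i^+=r_i\exp(i^{1/10}),\qquad
\Delta_i(w)=\lambda(T)\big[(Y_{i+1}-Y_i)(w)-(Y_{i+1}-Y_i)(x)\big].
\]
For $j\le i<n$, let $B_i$ be the event that at least one of the following
holds:
\begin{itemize}
\item[(A)] some descendant of $\Pi_i$ with no strict ancestor in $D_{i+1}$
lies outside $B(x,r_i^+)$;
\item[(B)] $i\ge T/2$, and $|\Delta_i(w)|>(d_n/r_i)^{1/2}$ for some
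$w\in B(x,8d_n)$;
\item[(C)] $i\ge T/2$, and $|\Delta_i(w)|>(Tr_n/r_i)^{1/2}$ for some
$w\in D_n$.
\end{itemize}

\begin{lemma}\label{lem:bad}
Let $y$ lie in the box with corner $x$, and let $T$ be large. Then
$Q_y(B_i\mid\F_i)\le C\rho_i^{-2}$ on $\{W_i(y)\ge0\}$. If $W_l(y)\ge0$
for $j\le l\le i$, and none of $B_j,\dots,B_{i-1}$ occurs, then
\begin{equation}\label{eq:flat}
\max_{w\in B(x,8d_n)}|Z_i(w)-Z_i(x)|\le C/\tau,\qquad
\max_{w\in D_n}|Y_i(w)-Y_i(x)|\le CT^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
There are at most $Ci^2r_i^2$ pioneers of $D_i$. By (F3), event (A) has
conditional $\PP$-probability at most $Ci^2\exp(-2i^{1/10})$. Separate
the cases in which $Z_{i+1}(y)-Z_i(y)$ does and does not exceed
$i^{1/10}$. Proposition \ref{prop:step} then bounds the
$Q_y$-probability of (A) by $Ci^{-2}+Ci^2\exp(-i^{1/10})$.

Let $i\ge T/2$, $w\in B(x,9d_n)$ and $\delta=d_n/r_i\le C\rho_i^{-2}$. On
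$\partial D_{i+1}$ we have $|g_w-g_x|\le C\delta g_y$. Since $g_w-g_x$ is
harmonic off $D_{i+1}$, the conditional $\PP$-mean of $\Delta_i(w)$ comes
only from killing outside $\Lambda$. It is $O(Te^{-2i})=O(\delta)$. By
Lemma \ref{lem:cum}, tilting changes the mean by $O(\delta)$, and the
tilted variance is $O(\delta^2)$. The function $\Delta_i^2$ is
subharmonic on $B(x,r_n/2)$. So by (F2), its maximum over $B(x,8d_n)$ has
mean $O(\delta^2)$, and (B) has probability $O(\delta)$.

For $w\in D_n$, the same calculation bounds the second moment of
$\Delta_i(w)$ by $C(\tau)(r_n/r_i)^2$. By a union bound, (C) has
probability at most $C(\tau)r_n/(Tr_i)$. This is less than $\rho_i^{-2}$
for large $T$.

Finally, for $i\le T/2+1$ and $w\in D_n$ we have
$|Y_i(w)-Y_i(x)|\le Ci^2r_n/r_i=o_T(1)$. For later levels, sum the
thresholds in (B) and (C).
\end{proof}

Let $\G_k$ be the event of Lemma \ref{lem:llt} for $x$ and these events
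$B_i$. Define $A_x$ to be the event that all of the following hold:
$\zeta_a\in I$; the event $\G_n$ occurs; no descendant of $\Pi_n$ leaves
$B(x,r_n^+)$; and the core of the box with corner $x$ contains a high
point. The radii $r_i^+$ decrease. Hence
\begin{equation}\label{eq:confine}
\text{on $A_x$, no descendant of $\Pi_i$ leaves $B(x,r_i^+)$, for $j\le i\le n$.}
\end{equation}
Let $N_a$ be the number of $x\in d_n\Z^4$ with $a_j(x)=a$ for which $A_x$
occurs, and put $N=\sum_{a\in\mathcal C}N_a$. Clearly
$\{N\ge1\}\subset\HH_\theta$.

\begin{prop}\label{prop:typical}
We have $R^2\PP(\HH_\theta,N=0)=o(1)$. Also, for each $j_1\ge j_*$ there
is an event $\Omega$ with $R^2\PP(\Omega^c)\le C/j_1$ such that
$R^2\EE[\mathcal D;\Omega]\le C(j_1)$ for large $j$ and $T$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:tilt}, $\EE[e^{\lambda(T)L(y)/\beta}-1]\le Cg(y)$. So
$y$ is high with probability at most $Cg(y)T^2e^{-4T}$, and the points
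with $|y|\le\sqrt R$ are negligible.

For $\sqrt R<|y|\le R/2$, let $i(y)$ be the least $i\ge j_1$ with
$|y|\ge4r_i$. Put $\Omega=\bigcap_i\Omega(\{y:i(y)=i\},i)$. By
\eqref{eq:start}, $\EE\,\omega_i(y)\le Ci^2e^{-4T}|y|^{-2}$. Moreover
\begin{equation}\label{eq:sum}
\sum_yi(y)^2e^{-4T}|y|^{-2}\le Cj_1^2R^{-2}.
\end{equation}
Proposition \ref{prop:upper}(b) now gives the bound on $\PP(\Omega^c)$.
Next, $\mathcal D_a\le C\sum_y\omega_j(y)$, the sum being over the cell of
$a$. So \eqref{eq:super} and \eqref{eq:sum} give the bound on
$\EE[\mathcal D;\Omega]$.

By Proposition \ref{prop:upper}(a), $\PP(y\text{ is high},\Omega)$ is at
most $C(j_1)$ times the term of \eqref{eq:sum} indexed by $y$. We may
therefore discard, at a cost $o(1)R^{-2}$, the points with $i(y)>j/2$,
those with $|y|>R/2-2r_j$, and those outside the cores.

Let $y$ be one of the remaining points, and let $x=a_n(y)$. Use the chain
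for $y$ formed by $D_i(x)$ for $i(y)\le i\le n$ and by $D_i(y)$ for
$n<i\le\bar T-j_1$. On $\Omega$, we have $W_i(y)\ge0$ along this chain.
Let $S$ be the time in Lemma \ref{lem:ballot}(b) for the sequence
$u_i(y)$, the events $B_i$ and $\gamma=\frac1{16}$. Combine that lemma
with \eqref{eq:LR}, \eqref{eq:start} and Proposition \ref{prop:upper}(a),
the last applied from level $S$. This gives
\[
\PP(y\text{ is high},\ \Omega,\ S\le n)
\le C(j_1)(j\wedge\tau)^{-1/32}\,i(y)^2e^{-4T}|y|^{-2}.
\]
If $S=\infty$, then $\zeta_a\in I$, and \eqref{eq:flat} gives
$u_i(x)\in J_i^{1/8}$ for $j\le i\le n$. So $\G_n$ occurs. If in addition
$y$ is high, then $A_x$ can fail only because a descendant of $\Pi_n$
leaves $B(x,r_n^+)$. By (F3), this has conditional probability $o_T(1)$.
That is also $o_T(1)\omega_n(y)$, since $\omega_n(y)\ge c(\tau)$ when
$S=\infty$.

Summing over $y$, we find $R^2\PP(\HH_\theta,N=0)\le C/j_1+o(1)$. The
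number $j_1$ is arbitrary.
\end{proof}

\subsection{First and second moments}
Put $p_a=\EE[N_a\mid\F^a]$.

\begin{prop}\label{prop:first}
There are constants $\alpha_\tau\in[0,C]$, not depending on $T$, $j$ or
$\theta$, such that
\[
p_a=(\alpha_\tau e^{-\theta}+o(1))\,\mathcal D_a .
\]
For suitable fixed $j,\tau$ and all large $T$, we also have
$p_a\ge c(j,\tau)>0$ on $\{\zeta_a\in I\}$.
\end{prop}

\begin{proof}
As $T\to\infty$, $r_n\to e^\tau$ and $\rho_n\to\tau$. Neither $e^{2\tau}$
nor $e^\tau/\tau^2$ is an integer, so the set $D_n-x$ and the number
$d_n$ are eventually constant. On $\G_n$, \eqref{eq:flat} gives
$Y_n(w)\sim4T^2$ for every $w\in D_n$. The matrix $(g(w-z))_{w,z\in D_n}$
is positive definite. So $\Pi_n/T^2$, translated by $-x$, converges to a
fixed multiple of the equilibrium measure of $B(0,e^\tau)$.

Given $\F_n$, the vector of local times in the box is a sum of
independent vectors, one for each pioneer. Their fourth moments are
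bounded, by Lemma \ref{lem:cum}(ii). Their first and second moments
converge to those without killing, because $\Lambda-x$ contains
$B(0,R/2)$. By Lyapunov's theorem, the vector
$\lambda(T)(L(y)/\beta-Y_n(y))$, indexed by $y$ in the core, converges in
law to a centered Gaussian vector $\phi$. The law of $\phi$ depends only
on $\tau$, and its coordinates have positive variance. (The means are
$o_T(1)$, since killing changes $\EE[L(y)/\beta\mid\F_n]$ by
$O(T^2r_n^2R^{-2})$.) Also
\[
\lambda(T)Y_n(x)-(4T-2\log T+\theta)=-8\tau+14\log\tau-W_n(x)-\theta+o_T(1).
\]

Define the positive continuous functions
\begin{gather*}
\Psi(w)=\PP(\max\phi\ge w+8\tau-14\log\tau),\\
\psi(u)=d_n^{-4}\tau^{-13}e^{4\tau+u\sqrt{8\tau}}\,\Psi(u\sqrt{8\tau}).
\end{gather*}
The condition that no descendant of $\Pi_n$ leaves $B(x,r_n^+)$ fails
with probability $o_T(1)$. So by \eqref{eq:flat}, on
$\G_n\cap\{\zeta_a\in I\}$, the probability $\PP(A_x\mid\F_n)$ lies
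between the two values $\Psi(W_n(x)+\theta\pm C/\tau)$, up to $o_T(1)$.
Note that $T\mu_ne^{b_n-4T}\to\tau^{13}e^{-4\tau}$. Thus, on this event,
\begin{equation}\label{eq:term}
\PP(A_x\mid\F_n)=d_n^4\,T\mu_n\,e^{Z_n(x)-4T}\,\widetilde\psi,
\end{equation}
where $\widetilde\psi$ lies, up to $o_T(1)$, between the two values
\[
e^{-\theta\mp C/\tau}\,\psi\Big(u_n+\frac{\theta\pm C/\tau}{\sqrt{8\tau}}\Big).
\]

Next we bound $\psi$. Given $w>0$, choose $\Pi_n$ to be a multiple of the
equilibrium measure, rounded to integers, with $W_n(x)\to w$. Then $Z_n$
is constant on $D_n$ up to $o_T(1)$. For $\theta=0$, the probability that
the core contains a high point tends to $\Psi(w)$. Corollary
\ref{cor:box} therefore gives
\begin{equation}\label{eq:psi}
\psi(u)\le C\big(H(u)+\tau^{-1/8}\Phi(u)\big),\qquad u>0.
\end{equation}
Put $\alpha_\tau=\sqrt{2/\pi}\int_0^\infty u\psi(u)\,du$, which is at most
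$C$.

Apply \eqref{eq:llt} to the minimum of $CH^+$ and each of the two
translates of $\psi$. By \eqref{eq:psi} and the bound
$\int\Phi\,d\nu_n\le C\tau^{1/16}$, taking this minimum changes the
integrals by $o(1)$. The translation changes
$\int_0^\infty u\psi(u)\,du$ by $o(1)$ as well. With \eqref{eq:LR} and
\eqref{eq:term}, we obtain on $\{\zeta_a\in I\}$
\[
\PP(A_x\mid\F^a)=d_n^4\,T\mu_j\,e^{Z_j(x)-4T}H(u_j(x))\,(\alpha_\tau e^{-\theta}+o(1)).
\]
The cell of $a$ contains $(1+o_T(1))(d_j/d_n)^4$ corners $x$. Since
$T\mu_j\to j$ and $d_j^4e^{-4T}\to j^{-8}e^{-4j}$, the first assertion
follows.

For the second, choose $j$ and $\tau$ so that $\int H\,d\nu_n\ge\frac12$
for large $T$, and note that $\widetilde\psi\ge c(\tau)$ on $\G_n$.
\end{proof}

The next estimate holds for the process started from one particle at the
origin. It also holds, with $x'$ restricted to the cell of $a=a_j(x)$,
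for the process started from a configuration on $\partial B(a,r_j)$. Let
$\Xi(x)$ be the supremum of $\EE[e^{Z_i(y)};\Pi_i\ne0]$ over
$j\le i\le n$ and $|y-x|\le3d_i$, for the chain $D_i(x)$.

\begin{prop}\label{prop:second}
Summing over $x'\ne x$ with $|x'-x|\le10r_j^+$, we have for large $T$
\[
\sum_{x'}\PP(A_x\cap A_{x'})\le C\big(e^{-j^{1/3}}+je^{-\tau^{1/3}}\big)\,d_n^4e^{-4T}\,\Xi(x).
\]
\end{prop}

\begin{proof}
We will use the fact that $u_i\in J_i^{1/8}$ implies
$W_i\ge c\rho_i^{3/8}$.

\medskip\noindent\textbf{A. Pairs with $|x-x'|>\exp(T^{1/3})$.}
Let $m$ be the least level above $j$ with $r_m^+\le|x-x'|/4$. Then
$|x-x'|\le Cr_m^+$ and $\tau_m\ge T^{1/3}/2$. Stop each line of descent
when it first enters $D_m(x)\cup D_m(x')$. By \eqref{eq:confine}, on
$A_x\cap A_{x'}$ the stopped particles in each of these balls are exactly
the pioneers of that ball.

Given the stopped process, the two families of descendants are
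independent. For $A_x$ to occur, the first family must keep $W_i(x)\ge0$
for $m\le i\le n$, satisfy the hypotheses of Corollary \ref{cor:box}, and
produce a high point in the box. By that corollary and \eqref{eq:super},
this has probability at most $Cd_n^4\omega_m(x)$, where the weight is
computed from the stopped particles. The same holds for $x'$. We may also
require $W_m(x')\ge c\rho_m^{3/8}$, and then
\[
\omega_m(x')\le m^Cr_m^{-4}\exp(-c\rho_m^{3/8}).
\]
The stopped particles in $D_m(x)$ are always among its pioneers, so the
weight for $x$ has mean at most $Cm^2e^{-4T}\Xi(x)$.

At most $C(r_m^+/d_n)^4$ corners $x'$ correspond to a given $m$. So the
pairs in this case contribute at most
\[
d_n^4e^{-4T}\Xi(x)\sum_mm^C\exp\big(4m^{1/10}-c\rho_m^{3/8}\big).
\]
For $m\le T/2$ we have $\rho_m\ge m/3$, and for the other $m$ we have
$\rho_m^{3/8}\ge cT^{1/8}$. The sum is therefore at most $Ce^{-j^{1/3}}$.

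\medskip\noindent\textbf{B. Pairs with $|x-x'|\le\exp(T^{1/3})$.}
Let $y$ and $y'$ be points of the two cores, so that $|y-y'|\ge d_n/\tau$.
Let $k$ be the largest level, at most $n$, with $|y-y'|\le d_k$. Then
$\tau_k\le2T^{1/3}$ and $r_k\le C\rho_k^3|y-y'|$. The balls $D_i(x)$,
$i\le k$, form a chain for $x$, $y$ and $y'$.

On $A_x$, the descendants of $\Pi_k$ stay in $U=B(x,r_k^+)$. We have
$\lambda_k\ge\lambda(T)+\lambda(T)^2\log r_k$, and on $\G_k$ we have
$Y_k(y)+Y_k(y')=O(T^2)$. So Lemma \ref{lem:two} and Markov's inequality
give
\[
\PP(A_x;\ y\text{ and }y'\text{ are high})
\le C\rho_k^CT^4e^{-8T}\,\EE[e^{Z_k(y)+Z_k(y')};\G_k].
\]
On $\G_k$, \eqref{eq:flat} implies
\[
e^{Z_k(y)}\le Ce^{4T}T^{-2}r_k^{-4}\rho_k^{14}\exp(-c\rho_k^{3/8}).
\]
For the other factor we use the law $Q_{y'}$, while the barrier remains
that of $x$. On $\G_k$ we have $V_k^{1/8}(x)\ge c\mu_k/\rho_k$. Lemma
\ref{lem:ballot}(a) thus gives
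\[
Q_{y'}(\G_k\mid\F_j)\le C\rho_k\mu_j/\mu_k\le Cj\rho_k^2T^{-2}.
\]
By \eqref{eq:LR}, $\EE[e^{Z_k(y')};\G_k]\le Cj\rho_k^2T^{-2}\Xi(x)$.

The powers of $T$ cancel. It remains to sum over at most $Cr_k^4$ points
$y'$, over $k\le n$, and over at most $d_n^4$ points $y$. The result is at
most $Cje^{-\tau^{1/3}}d_n^4e^{-4T}\Xi(x)$.
\end{proof}

\subsection{Convergence of the count}\label{ssec:conv}
We first show that $N$ behaves like a Poisson variable with a random
mean.

\begin{lemma}\label{lem:poisson}
$R^2\,\EE\big[F\big(\one\{N=0\}-\exp(-\sum_ap_a)\big)\big]=o(1)$.
\end{lemma}

\begin{proof}
Order $\mathcal C$, and put
$\Gamma_a=\prod_{a'<a}\one\{N_{a'}=0\}\prod_{a'>a}e^{-p_{a'}}$. The
expectation in the lemma equals
\begin{equation}\label{eq:tel}
\sum_a\EE\big[F\,\Gamma_a\,(\one\{N_a=0\}-e^{-p_a})\big].
\end{equation}
Let $U_a=B(a,2r_j^+)$. Both $N_a$ and $p_a$ are determined by the
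particles located in $U_a$ and their ancestral paths. Write $a\sim a'$ if
$a\ne a'$ and $|a-a'|\le8r_j^+$. Define $F_a$ as $F$, but counting only
particles outside $U_a$. Define $\Gamma_a'$ by deleting from $\Gamma_a$
the factors with $a'\sim a$. We simplify \eqref{eq:tel} in three steps.

First replace $F$ by $F_a$. Since
$\sum_a\Gamma_a(\one\{N_a\ge1\}+1-e^{-p_a})\le2$, the error is at most
$2\EE\max_a|F-F_a|$. The expected number of ordered pairs of particles in
one generation at distance at most $4r_j^+$ is bounded by
\[
1+\sigma^2\sum_{|z|\le4r_j^+}G(z)\le C(r_j^+)^2.
\]
By (F4) and the Cauchy--Schwarz inequality, the error is at most
$CR^{-3}r_j^+=o(1)R^{-2}$.

Next replace $\Gamma_a(\one\{N_a=0\}-e^{-p_a})$ by $\Gamma_a'(p_a-N_a)$.
The error is at most
\[
\sum_a\EE\big[N_a(N_a-1)+p_a^2\big]+\sum_{a\sim a'}\EE\big[(N_a+p_a)(N_{a'}+p_{a'})\big].
\]
By Proposition \ref{prop:first} and \eqref{eq:start}, we have
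$p_a\le e^{-j^{1/3}}$ and $\sum_a\EE p_a\le CjR^{-2}$. Each $a$ has at
most $Cj^8\exp(4j^{1/10})$ neighbors $a'\sim a$. So the terms that
contain a factor $p$ sum to $o(1)R^{-2}$. The same is true of the other
terms, by Proposition \ref{prop:second} and the bound
$\Xi(x)\le C|x|^{-2}$.

Finally, let $\Gamma_a^\circ$ be the value of $F_a\Gamma_a'$ after all
strict descendants of the pioneers of $B(a,r_j)$ are removed. It is
$\F^a$-measurable, so $\EE[\Gamma_a^\circ(p_a-N_a)]=0$. It equals
$F_a\Gamma_a'$ unless one of those descendants leaves $U_a$. By
\eqref{eq:confine}, this cannot happen if $N_a\ge1$. By (F3), it has
conditional probability at most $Cj^2\exp(-2j^{1/10})$ if $p_a>0$. Hence
\[
\sum_a\big|\EE[F_a\Gamma_a'(p_a-N_a)]\big|\le Cj^3\exp(-2j^{1/10})R^{-2}.\qedhere
\]
\end{proof}

The variables $\zeta_a$ involve only macroscopic balls, and so they have
a scaling limit.

\begin{lemma}\label{lem:macro}
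Fix $j$, and let $\mathbf v=(X,(\zeta_a)_{a\in\mathcal C})$. As
$T\to\infty$, the finite measures $R^2|v|^2\,\PP(\mathbf v\in dv)$
converge weakly. Each coordinate $\zeta_a$ has unbounded support under
the limit.
\end{lemma}

\begin{proof}
Each coordinate has the form $R^{-2}\sum\varphi(\text{position}/R)$. The
sum runs over the particles at which a stopping time of the ancestral
path occurs before that path leaves $\Lambda$. The stopping time is
either the entrance time of a ball or the fixed time
$\lfloor\xi R^2\rfloor$. The rescaled balls converge, and $\varphi$
converges uniformly to a bounded continuous function.

Expand a product of $m$ coordinates as a sum over $m$-tuples of
particles, and classify the tuples by the shape of the tree that they
span. There are $(2m-3)!!$ binary shapes with $m$ labeled leaves. Each
contributes $R^{-2m}\sigma^{2(m-1)}$ times a sum, over the generations of
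its $m-1$ branch points, of an expectation for simple random walks glued
along the shape. Every other shape has at most $m-2$ such free
generations, and its total contribution is $O(R^{-4})$. The time for
which a walk stays in $\Lambda$ has exponential tails on the scale $R^2$.
Entrance and exit times of balls are almost surely continuous functionals
of Brownian motion. So Donsker's theorem and dominated convergence show
that $R^2$ times each mixed moment converges.

Integrating over the branch points one at a time bounds the limiting
contribution of a binary shape by $C(j)^m$. The limiting moments are thus
at most $C(j)^mm!$, and the method of moments applies.

For the $m$th moment of a single $\zeta_a$, restrict all branch points to
a fixed small ball in the interior of the rescaled set
$\Lambda\setminus B(a,r_j)$. Each shape then contributes at least
$c(j)^m$. So the limiting moment is at least $c(j)^m(2m-3)!!$, which is
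impossible for a bounded support.
\end{proof}

We now choose the endpoints of $I$ so that they are not atoms of any
coordinate $\zeta_a$ under the limit measure.

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Propositions \ref{prop:typical} and \ref{prop:first}, for every $j_1$,
\[
R^2\,\EE\Big|\exp\Big(-\sum_ap_a\Big)-\exp(-\alpha_\tau e^{-\theta}\mathcal D)\Big|
\le C/j_1+C(j_1)\,o(1).
\]
Together with Proposition \ref{prop:typical} and Lemma \ref{lem:poisson},
this yields
\begin{equation}\label{eq:final}
R^2\EE[F;\HH_\theta]=R^2\EE\big[F\big(1-\exp(-\alpha_\tau e^{-\theta}\mathcal D)\big)\big]+o(1).
\end{equation}
The integrand on the right is a bounded function of $\mathbf v$. It
vanishes near $0$, and it is continuous almost everywhere for the limit
measure in Lemma \ref{lem:macro}. So for fixed $j$ and $\tau$ the
expectation term converges to a finite limit. The upper and lower limits
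of the left side do not depend on $j$ or $\tau$, and \eqref{eq:final}
shows that they are finite and equal.

If $f_0$ vanishes near $0$, then $R^2\EE F$ converges as well. The limit
of $R^2\EE[F;\HH_\theta^c]$, as a function of $e^{-\theta}$, is then a
pointwise limit of Laplace transforms of measures with bounded mass. (Use
one sequence $(j,\tau)$ for all rational $\theta$, and then monotonicity
in $\theta$.) By the continuity theorem it is itself such a transform.

For positivity, fix $j$ and $\tau$ as in the last assertion of
Proposition \ref{prop:first}, and fix $a\in\mathcal C$. In this paragraph
constants may depend on $j$ and $\tau$. By Lemma \ref{lem:macro},
$\zeta_a>\max I$ with probability at least $cR^{-2}$. On this event,
delete pioneers one at a time until $\zeta_a\in I$. Deletion can only
lower local times. For the process started from the remaining pioneers,
$\EE N_a\ge c$, and $\Xi(x)\le C$ by Lemma \ref{lem:tilt}. Proposition
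\ref{prop:second} gives $\EE N_a^2\le C\EE N_a+C$. Hence
$\PP(N_a\ge1)\ge c$ for this process, and $\PP(\HH_0)\ge cR^{-2}$.
\end{proof}

\subsection{Removal of the killing}\label{ssec:end}
We return to the process without killing. By (F3), outside an event of
probability at most $CR^{-2}$ it stays in $B(0,R/2)$. In that case
$\HH_\theta$ is the event $\{M\ge m\}$, where
$m=\beta(T+\log T)(4T-2\log T+\theta)$. As $T\to\infty$,
\begin{equation}\label{eq:root}
\frac{\pi\sqrt m}{2\sigma}=2T+\frac12\log T+\frac\theta4+o_T(1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Fix $\theta$, and let $T$ be determined by $m$. By \eqref{eq:root},
\[
m^{1/4}\exp(-\pi\sqrt m/(2\sigma))\sim c_0e^{-\theta/4}R^{-2},
\]
where $c_0>0$ does not depend on $\theta$. Apply Proposition
\ref{prop:main} with $f_0\equiv1$. It shows that the ratio of
$\PP(M\ge m)$ to the left side has finite upper and lower limits. They
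differ by at most $Ce^{\theta/4}$, with $C$ independent of $\theta$.
Letting $\theta\to-\infty$ shows that the limit exists. It is positive,
because $\HH_0$ implies $M\ge m$ for the value of $m$ that corresponds to
$\theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
Fix $\xi,\eta\in(0,1)$ and put $R=\sqrt{t/\xi}$. Choose $f_0$ to be $0$ on
$[0,\eta\xi]$ and $1$ on $[2\eta\xi,\infty)$. By (F3) and (F4), outside an
event of probability at most $C(\xi+\eta)/t$, the process stays in
$B(0,R/2)$ and $F$ is the indicator that generation $t$ is not empty.
Here $t$ is large, and $C$ does not depend on $\xi$ or $\eta$.

By \eqref{eq:root}, the threshold in the theorem corresponds to
$\theta=4z+c_\xi+o_T(1)$ for a constant $c_\xi$. The events $\HH_\theta$
are monotone in $\theta$, and the last limit in Proposition
\ref{prop:main} is continuous in $\theta$. So the upper and lower limits
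of the conditional probability in the theorem are both within
$C(\xi+\eta)$ of a Laplace transform evaluated at $e^{-4z}$. Let
$\xi,\eta\to0$. The limit exists, and by the continuity theorem it equals
$\EE\exp(-\mathcal Ze^{-4z})$ for some $\mathcal Z$ with values in
$[0,\infty]$.

Let $m$ now denote the threshold for $M$ in the theorem. By Theorem
\ref{thm:tail}, $t\,\PP(M>m)\to c_1e^{-z}$ with $c_1>0$. By (F4), the
limit function is therefore at least $1-Ce^{-z}$, and so
$\mathcal Z<\infty$ almost surely. On the other hand, given survival,
generation $t$ has at least $\eta t$ particles with asymptotic
probability at least $1-C\eta$. Each of them starts an independent copy
of the process. So the limit function is at most
$C\eta+\exp(-c_1\eta e^{-z})$. Letting $z\to-\infty$ and then $\eta\to0$
gives $\mathcal Z>0$ almost surely.
\end{proof}

\section{Appendix: Proofs of Lemmas \ref{lem:tilt}--\ref{lem:two}}

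We translate so that $y=0$. Write $\Var v=P(v^2)-(Pv)^2$. For small $v$,
the quantity $\A v(z)$ is an analytic function of the values of $v$ at
the neighbors of $z$, and
\begin{equation}\label{eq:A}
\A v=Pv+\tfrac12\sigma^2(Pv)^2+\tfrac12\Var v+O(P|v|^3).
\end{equation}
Put $s(z)=T-\log\ip z$. For a smooth function $\varphi$, let
$\|\varphi\|_z$ be the largest absolute value of its first three
derivatives on $[s(z)-1,s(z)+1]$. The function $g$ is harmonic off $0$.
So the discrete product rule, Taylor's formula and (F1) give, for
$z\ne0$,
\begin{equation}\label{eq:taylor}
(P-I)(g\,\varphi(s))(z)=\tfrac12\sigma^2g(z)^2
\big[\varphi'(s)+\tfrac12\varphi''(s)+O(\|\varphi\|_z/\ip z)\big].
\end{equation}
We also use two elementary consequences of (F1). If $p>4$, then
$G*\ip\cdot^{-p}\le Cg$. If $0<\alpha<1$, then
$w_\alpha=G*\ip\cdot^{-2-2\alpha}$ is comparable to
$\ip\cdot^{-2\alpha}$.

\subsection{Proof of Lemma \ref{lem:tilt}}
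On $\bar\Lambda$ we have $j_0-1\le s(z)\le T$. Let $\varphi=1/\ell$, where
\[
\ell(s)=s+\log s-A-s^{-1/2}
\]
and $A$ is a constant to be chosen. If $j_0$ is large in terms of $A$,
then
\[
\varphi'+\tfrac12\varphi''+\varphi^2
=\ell^{-2}\big(1-\ell'-\tfrac12\ell''+\ell'^2/\ell\big)\le-\tfrac14s^{-7/2}.
\]
Also $\varphi(s)\le2/s\le2(1+\log\ip z)/T$ and
$\|\varphi\|_z\le C\varphi(s)^2$. Put $v_0=g\varphi(s)$. By
\eqref{eq:taylor}, for $z\in\Lambda\setminus\{0\}$,
\[
(P-I)v_0+\tfrac12\sigma^2(Pv_0)^2+\Var v_0+CP(v_0^3)
\le-cT^{-7/2}g^2+C_1T^{-2}\ip z^{-9/2},
\]
where $C_1$ does not depend on $A$.

Choose $C_0$ so that $\chi=C_0G-G*\ip\cdot^{-9/2}$ is nonnegative. Then
$\chi\le Cg$, and $(P-I)\chi=\ip z^{-9/2}$ off $0$. Let
$v=v_0-C_1T^{-2}\chi$. For large $T$ we have $0\le v\le v_0$ and
$\frac12\Var v\le\Var v_0+CT^{-4}g^2$. So \eqref{eq:A} gives $\A v\le v$
on $\Lambda\setminus\{0\}$.

At the origin, $v-\A v=\varphi(T)/\beta+O(T^{-2})$. If $|s(z)-s|\le1$,
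then $v(z)/g(z)\ge\varphi(s+1)-CT^{-2}$. The constants in these two
estimates do not depend on $A$, whereas
$\varphi(s+1)-\lambda(s)\ge(A-2)/(2s^2)$. So a large $A$ gives both
remaining inequalities. Finally $v\le3g/j_0$, which is at most
$\varepsilon g$ for large $j_0$. \qed

\subsection{Proof of Lemma \ref{lem:cum}}
Let $\widetilde P$ be the derivative of $\A$ at $K_{h_0}$. It is a
nonnegative kernel, and for $z\in U$ it satisfies
$\widetilde P(z,z')\le(1+C\varepsilon\ip z^{-2})P(z,z')$. For small
$\varepsilon$ and each $\alpha=1-m/40$ with $1\le m\le20$, we therefore
have
\[
(I-\widetilde P)w_\alpha\ge\tfrac12\ip\cdot^{-2-2\alpha}\quad\text{on }U.
\]
Since $U$ is finite, this yields a maximum principle. For any function
$e$, any $b\ge0$ and $1\le m\le20$,
\begin{equation}\label{eq:mp}
\begin{gathered}
\text{if }|(I-\widetilde P)e|\le b\,g^2\ip\cdot^{m/20}\text{ on }U
\text{ and }|e|\le b\,g\ip\cdot^{m/20}\text{ on }\bar U\setminus U,\\
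\text{then }|e|\le Cb\,g\ip\cdot^{m/20}\text{ on }U.
\end{gathered}
\end{equation}
The same strict inequality shows that $K_{h_0}$ plus a small multiple of
$w_\alpha$ satisfies the hypothesis of \eqref{eq:comp} for $h_0+t|h|$,
when $t>0$ is small enough. So $K_{h_0+th}$ is finite and analytic near
$t=0$, and its derivatives there are the $\kappa_m$.

Differentiating \eqref{eq:rec} gives
\[
\kappa_1=h+\one_U\widetilde P\kappa_1,\qquad
\kappa_m=\one_U(\widetilde P\kappa_m+e_m)\quad(m\ge2).
\]
Here $e_m(z)$ is a linear combination, with bounded coefficients, of
products of at least two lower cumulants. These are evaluated at
neighbors of $z$, and their orders add up to $m$. In both cases (i) and
(ii), \eqref{eq:mp} gives the asserted bound for $\kappa_1$ on $\bar U$.
If the bound holds for all orders below $m$, then
$|e_m|\le C\delta^mg^2(\ip\cdot/r)^{m/20}$. Another application of
\eqref{eq:mp} completes the induction. \qed

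\subsection{Proof of Lemma \ref{lem:three}}
Now $\widetilde P=P$. Write $r=r_{i+1}$, $t=\log(\ip z/r)$ and
$\epsilon=\rho_i^{-2}$, and note that
$1/r+(r/R)^{1/4}\le C\epsilon$. By optional stopping,
$\kappa_1=g+O(R^{-2})$ on $\bar U$. This is the first assertion.

By \eqref{eq:A}, on $U$,
\begin{align*}
(I-P)\kappa_2&=\sigma^2(P\kappa_1)^2+\Var\kappa_1,\\
(I-P)\kappa_3&=3\sigma^2(P\kappa_1)(P\kappa_2)
+3\big[P(\kappa_1\kappa_2)-(P\kappa_1)(P\kappa_2)\big]+O(g^3).
\end{align*}
By \eqref{eq:taylor},
\begin{align*}
(I-P)(2tg)&=\sigma^2g^2+O(g^2/\ip z),\\
(I-P)(6(t^2+t)g)&=6\sigma^2tg^2+O\big(g^2(1+|t|)/\ip z\big).
\end{align*}
On $\partial D_{i+1}$ we have $t=O(\epsilon)$. On
$\bar U\setminus\Lambda$ we have $\ip z\asymp R$, so that
$t\le C\epsilon(\ip z/r)^{1/2}$ and $t^2\le C\epsilon\ip z/r$.

Apply \eqref{eq:mp} to $\kappa_2-2tg$ with $m=10$. Insert the result in
the equation for $\kappa_3$, and apply \eqref{eq:mp} again with $m=20$.
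This gives
\[
|\kappa_2-2tg|\le C\epsilon g(\ip z/r)^{1/2},\qquad
|\kappa_3-6(t^2+t)g|\le C\epsilon g\ip z/r .
\]
On $\partial D_i$ we have $t=T/\bar T+O(\epsilon)$, and the lemma follows.
\qed

\subsection{Proof of Lemma \ref{lem:two}}
By \eqref{eq:taylor} with $\varphi(s)=T-s$, we have
$(I-P)(g\log\ip z)=\frac12\sigma^2g^2+O(\ip z^{-5})$. Therefore
\begin{equation}\label{eq:Gg}
G*(\tfrac12\sigma^2g^2)=g\,(\log\ip z+O(1)).
\end{equation}
Write $\lambda=\lambda(T)$ and $\bar g=g_y+g_{y'}$, and put
\[
e=(\tfrac12\sigma^2+T^{-1/2})\bar g^2+C_1\bar g^3,\qquad
v=\lambda\bar g+\lambda^2G*e .
\]
By \eqref{eq:Gg}, $v=\lambda\bar g(1+O(T^{-2/3}))$ on $\bar U$. Also
$Pv\le v$ and $\Var\bar g\le C\bar g^3$. If $C_1$ and then $T$ are large,
\eqref{eq:A} gives $\A v-Pv\le\lambda^2e$ on $U$. Since
$v-Pv=h+\lambda^2e$, we conclude from \eqref{eq:comp} that $K_h\le v$.

Now let $r/2\le|z-y|\le2r$. Split the convolution at distance $r/3$ from
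$y$. This gives
\[
G*(g_yg_{y'})(z)\le Cr^{-2}\log(r/|y-y'|).
\]
Combine this with \eqref{eq:Gg} and the bounds $G*\bar g^3\le C\bar g$ and
$T^{-1/2}\log r\le C$. We obtain
$G*e(z)\le\bar g(z)\big(\log r+C\log(r/|y-y'|)\big)$, as required. \qed

\end{document}
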